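\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Navier--Stokes/mean curvature flow in three dimensions]{Partial Regularity and Global Brakke Solutions for Multiphase Navier--Stokes/Mean Curvature Flow in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

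\begin{abstract}
We study finitely many incompressible Newtonian fluids in $\R^3$, with equal densities and viscosities, whose interfaces carry surface tension and move by mean curvature relative to the flow. For all finite-energy data we construct a global solution that satisfies a local energy inequality. We then prove a Caffarelli--Kohn--Nirenberg theorem for every such solution. Outside a closed set of zero one-dimensional parabolic Hausdorff measure, the interface has bounded area ratios and satisfies Brakke's inequality, and the velocity is locally integrable to every power, also on the interface. The exceptional set consists exactly of singular points of the velocity, and it is empty at large times. Brakke solutions were previously known for shear-thickening fluids, and for two Newtonian fluids in the plane. The construction builds on the flow map discretization of Abels and Poiatti.
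\end{abstract}

\maketitle

\section{Introduction}

Consider $N\ge2$ incompressible Newtonian fluids filling $\R^3$. At time $t$ they occupy sets $\Omega_1(t),\dots,\Omega_N(t)$, separated by an interface $\Gamma(t)$. The interface carries surface tension, and phase change allows it to move relative to the fluid. We assume that the fluids share one density and one viscosity and that all interfaces have the same tension, and we choose units in which these three constants equal one. The velocity $u$, the pressure $p$ and the normal velocity $\mathcal V$ of the interface then satisfy
\begin{alignat}{2}
\pt u+(u\cdot\nabla)u-\Delta u+\nabla p&=H\,\cH^2\llcorner\Gamma(t),\quad \Div u=0\qquad&&\text{in }\R^3,\label{NS}\\
\mathcal V&=mH+u^\perp&&\text{on }\Gamma(t).\label{MCF}
\end{alignat}
Here $H$ is the mean curvature vector, $u^\perp$ is the normal part of $u$, and the mobility $m>0$ is arbitrary. The force in \eqref{NS} encodes the Young--Laplace law. Smooth solutions obey
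\begin{equation}\label{formal}
\frac{d}{dt}\Big(\frac12\int_{\R^3}|u|^2dx+\cH^2(\Gamma(t))\Big)=-\int_{\R^3}|\nabla u|^2dx-m\int_{\Gamma(t)}|H|^2d\cH^2 .
\end{equation}

For $N=2$ this system is the sharp interface limit of the Navier--Stokes/Allen--Cahn model as long as the limit stays smooth \cite{HL,AFLM}. Strong solutions exist for a short time \cite{AM}. Since interfaces pinch off and vanish, a global theory needs a weak form of \eqref{MCF}. The standard one is Brakke's inequality \cite{Br}: if $\mu_t$ is the area measure of the interface, counted with multiplicity, then
\begin{equation}\label{Brakke}
0\le\int_0^\infty\!\!\int\Big(\pt\varphi+(\nabla\varphi-\varphi H)\cdot(mH+u^\perp)\Big)d\mu_t\,dt
\end{equation}
for all test functions $\varphi\ge0$.

Liu, Sato and Tonegawa \cite{LST} constructed global solutions of this kind for two shear-thickening fluids in dimension $d=2,3$, with power-law exponent larger than $(d+2)/2$. The Newtonian exponent $2$ was left open. It is critical for $d=2$ and supercritical for $d=3$. The planar case has just been settled by Liu and Tonegawa \cite{LT}. In three dimensions, the best global result known to us is due to Poiatti \cite{Po}. According to the account in \cite[Section 1.3]{LT}, it provides two-phase varifold solutions with a transport equation for the phase and a sharp energy inequality of De Giorgi type, and it leaves integrality of the varifolds open. We know of no result on Brakke's inequality or on partial regularity for the Newtonian system in three dimensions. The obstacle is visible in \eqref{Brakke}: the bounds given by \eqref{formal} do not make $H\cdot u$ integrable on the moving interface.

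Here we treat the three-dimensional Newtonian problem, for any number of phases. Theorem \ref{thm1} gives, for all finite-energy data, a global solution with integral varifolds and a local inequality for the total energy. Theorem \ref{thm2} shows that every such solution satisfies \eqref{Brakke}, with locally bounded area ratios, outside a closed set $\cS$ of zero one-dimensional parabolic Hausdorff measure. This is the bound of Caffarelli, Kohn and Nirenberg \cite{CKN} for a single fluid. A point belongs to $\cS$ only if the velocity is singular there, so junctions, pinch-off and higher multiplicity do not by themselves contribute to $\cS$. We do not prove \eqref{Brakke} across $\cS$, and we do not exclude higher multiplicity.

The construction starts from an idea of Abels and Poiatti \cite{AP}, introduced for the Navier--Stokes/Mullins--Sekerka system. They discretize transport by composing the interface with the flow map of a regularized velocity. The interface step is then a step of the unperturbed gradient flow and keeps its geometric properties. The velocity is updated at every step, and the regularization is tied to the step size. We keep this design. Since we need a \emph{localized} dissipation inequality, we replace their minimization step by a short piece of the multiphase flow of Kim, Stuvard and Tonegawa \cite{KT,ST}. The fluid is driven by the curvature of the very varifold that is then transported, so the two terms $H\cdot u$ cancel before any limit is taken. A similar alternation of relaxation and transport was used by Yip \cite{Yip} for stochastic curvature flow.

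The regularity proof follows the outline of \cite{CKN}, with two new points. First, the mean velocity can sweep a large amount of area into a small ball, and this flux carries no factor of the dissipation. We control it by applying Simon's monotonicity inequality at a larger scale, chosen according to the local energy. Second, fluid and interface diffuse at different rates, while only the sum of their energies can be tested. We test with Huisken's kernel \cite{Hu} and estimate the resulting kinetic error through the Oseen tensor. Potential estimates of this type appear in \cite{OL,Ku} for a single fluid. The last step, which recovers \eqref{Brakke} by subtracting the kinetic energy balance from the total one, is the one used in \cite{LT}.

\medskip
\textbf{Structure of the paper.} Section \ref{S2} fixes notation and hypotheses. Section \ref{S3} defines suitable solutions and states the two theorems. Section \ref{S4} collects the tools. Existence is proved in Section \ref{S5} and partial regularity in Section \ref{S6}.

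\section{Functional setting and assumptions}\label{S2}

We write $\|\cdot\|$ for the norm of $L^2(\R^3)$ and $L^2_\sigma$ for the solenoidal fields in $L^2(\R^3)$. The operator $J_\rho$ is convolution in space with a standard radial mollifier supported in $B_\rho$. For $z=(x,t)$ we use the centered cylinders
\[
Q_r(z)=B_r(x)\times\big((t-r^2,t+r^2)\cap(0,\infty)\big).
\]
A set has $\cP^1$-measure zero if it can be covered by cylinders $Q_{r_j}(z_j)$ with $\sum_jr_j$ arbitrarily small.

\subsection{Measures and varifolds}
A varifold $V$ is a Radon measure on pairs $(x,P)$, where $x\in\R^3$ and $P$ is the orthogonal projection onto a plane. Its weight is denoted by $\mu$. We call $V$ \emph{admissible} if it is integral, $\mu(\R^3)<\infty$, and there is $H\in L^2(\mu)$ with
\begin{equation}\label{var}
\int\Div_P\xi\,dV=-\int H\cdot\xi\,d\mu,\qquad\Div_P\xi:=P:\nabla\xi,
\end{equation}
for all $\xi\in C^1_c$. The identity then holds whenever $\xi\in C^1$ and $\xi,\nabla\xi$ are bounded. We set $\xi^\perp=(I-P)\xi$ and $W=\int|H|^2d\mu$. We use the following facts.
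\begin{itemize}
\item An admissible varifold is determined by its weight, and $H=H^\perp$ holds $\mu$-a.e.\ \cite[Chapter 5]{Br}.
\item A sequence of admissible varifolds with $\mu(\R^3)+W$ bounded has a subsequence converging to an admissible varifold \cite{All}.
\item The density of $\mu$ is at least one at every point of its support, and
\begin{equation}\label{Simon}
\frac{\mu(B_r(x))}{r^2}\le C\Big(\frac{\mu(B_R(x))}{R^2}+\int_{B_R(x)}|H|^2d\mu\Big),\qquad0<r\le R;
\end{equation}
see \cite{Si} and \cite[Appendix A]{KS}. In particular $\mu(B_r(x))\le CWr^2$.
\end{itemize}

A \emph{partition} is a tuple $\chi=(\chi_1,\dots,\chi_N)$ of characteristic functions with $\sum_i\chi_i=1$ a.e., such that the interface measure $\sigma_\chi:=\frac12\sum_i|\nabla\chi_i|$ is finite. An \emph{open partition} consists of disjoint open sets $\Omega_1,\dots,\Omega_N$, possibly empty, such that $\Gamma=\R^3\setminus\bigcup_i\Omega_i$ is countably $2$-rectifiable and $\cH^2(\Gamma)<\infty$. Its characteristic functions form a partition with $\sigma_\chi\le\cH^2\llcorner\Gamma$.

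\subsection{Main assumptions}
\begin{itemize}
\item[(\textbf{A0})] $m>0$ and $N\ge2$.
\item[(\textbf{A1})] $u_0\in L^2_\sigma$ and $\chi_0$ is a partition.
\end{itemize}
We set $e_0=\frac12|u_0|^2dx+\sigma_{\chi_0}$ and $\cE_0=e_0(\R^3)$.

\section{Main results}\label{S3}

\begin{definition}[Suitable solutions]\label{def}
Let $(V_t)_{t>0}$ be a measurable family of varifolds, admissible for a.e.\ $t$, and let $\nu=\mu_t\,dt$. The triple $(u,V,\chi)$ is a suitable solution with data $(u_0,\chi_0)$ if the following hold.
\begin{enumerate}
\item (Energy inequality.) We have $u\in L^\infty(0,\infty;L^2_\sigma)$ and, for a.e.\ $t$,
\begin{equation}\label{EI}
\tfrac12\|u(t)\|^2+\mu_t(\R^3)+\int_0^t\big(\|\nabla u\|^2+mW\big)ds\le\cE_0 .
\end{equation}
\item (Momentum equation.) In the sense of distributions, with initial value $u_0$,
\begin{equation}\label{mom}
\pt u-\Delta u+\nabla p=g,\qquad g:=H\mu_t-(u\cdot\nabla)u,\qquad p:=\frac{x}{4\pi|x|^3}\ast g=\Delta^{-1}\Div g .
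\end{equation}
\item (Phases.) We have $\chi\in C([0,\infty);L^1_\loc)$ and $\chi(0)=\chi_0$. For a.e.\ $t$, $\chi(t)$ is a partition with $\sigma_{\chi(t)}\le\mu_t$. Moreover $\pt\chi_i+\Div(\chi_iu)=w_i\nu$ for some $w_i\in L^2(\nu)$.
\item (Local energy inequality.) For all $0\le\varphi\in C_c^\infty(\R^3\times[0,\infty))$,
\begin{align}
\iint\varphi|\nabla u|^2dx\,dt+m\int\varphi|H|^2d\nu\le{}&e_0(\varphi(0))+\int\big(\pt\varphi+(mH+u^\perp)\cdot\nabla\varphi\big)d\nu\notag\\
&+\iint\Big(\tfrac12|u|^2(\pt\varphi+\Delta\varphi)+\big(\tfrac12|u|^2+p\big)u\cdot\nabla\varphi\Big)dx\,dt .\label{LEI}
\end{align}
\end{enumerate}
\end{definition}

\begin{remark}\label{rem}
All terms are well defined. By \eqref{EI}, the total variation of $g(t)$ belongs to $L^2(0,\infty)$. Hence $p\in L^2_tL^{4/3}_{\loc}$, while $u\in L^2_{\loc}([0,\infty);L^4)$. By Lemma \ref{trace} below, $u(t)$ has a trace on the interface with $\int|u|\,d\mu_t\le CW(t)^{1/2}\|\nabla u(t)\|^{1/2}$, and this is locally integrable in time.
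\end{remark}

\begin{theorem}[Global existence]\label{thm1}
Under (\textbf{A0})--(\textbf{A1}) there is a suitable solution with data $(u_0,\chi_0)$.
\end{theorem}

We call a point of $\R^3\times(0,\infty)$ \emph{regular} if there is a constant $C$ such that
\begin{equation}\label{Morrey}
\esssup_{|s-t|<r^2}\Big(\int_{B_r(x)}|u(s)|^2dy+\mu_s(B_r(x))\Big)+\iint_{Q_r(z)}|\nabla u|^2+\int_{Q_r(z)}|H|^2d\nu\le Cr^2
\end{equation}
for all $r>0$ and all $z=(x,t)$ in a neighborhood of the point. The remaining points form the \emph{singular set} $\cS$, which is closed in $\R^3\times(0,\infty)$.

\begin{theorem}[Partial regularity and motion law]\label{thm2}
Every suitable solution has the following properties.
\begin{enumerate}
\item $\cP^1(\cS)=0$. The set $\cS\cap\{t\ge t_1\}$ is compact for every $t_1>0$, and $\cS\subset\{t\le C(m)\cE_0^2\}$.
\item Near a regular point, $u$ belongs to $L^q(dx\,dt)$ and to $L^q(\nu)$ for every $q<\infty$. Conversely, if $u\in L^q(dx\,dt)$ near a point for some $q>10$, then that point is regular.
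\item Brakke's inequality \eqref{Brakke} holds for all $0\le\varphi\in C_c^\infty\big((\R^3\times(0,\infty))\setminus\cS\big)$.
\item In the whole of $\R^3\times(0,\infty)$,
\begin{equation}\label{phase}
\pt\chi_i+\Div(\chi_iu)=-mH\cdot\nabla\chi_i,\qquad i=1,\dots,N .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
By (1), the singular times form a bounded, relatively closed subset of $(0,\infty)$ of zero $\cH^{1/2}$-measure. On each complementary interval, and in particular for $t>C(m)\cE_0^2$, the solution is a Brakke solution on all of $\R^3$. If $\mu_t\equiv0$, then (1) and (2) reduce to the partial regularity theorem of \cite{CKN}.
\end{remark}

\section{Technical lemmas}\label{S4}

\subsection{Preliminary results}

\begin{lemma}[Traces]\label{trace}
Let $\lambda$ be a measure on $\R^3$ with $\lambda(B_\rho(x))\le\Theta\rho^2$ for all balls, and let $f\in H^1(\R^3)$. Then $J_\rho f$ converges in $L^2(\lambda)$, and $\lambda$-a.e.\ along $\rho=2^{-j}$. Its limit, again called $f$, satisfies
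\begin{equation}\label{tr1}
\int|f-J_\rho f|^2d\lambda\le C\Theta\rho\|\nabla f\|^2,\qquad\int|f|^2d\lambda\le C\Theta\|f\|\,\|\nabla f\| .
\end{equation}
For an admissible varifold one may take $\lambda=\mu$ and $\Theta=CW$. Moreover,
\begin{equation}\label{tr2}
\int_{B_1}|f|^2d\mu\le C\Big(\mu(B_2)+\int_{B_2}|H|^2d\mu\Big)\|f\|_{L^2(B_2)}\|f\|_{H^1(B_2)} .
\end{equation}
\end{lemma}

\begin{proof}
For $\rho/2\le\rho'\le\rho$, Poincar\'e's inequality gives $|J_\rho f-J_{\rho'}f|^2(x)\le C\rho^{-1}\int_{B_\rho(x)}|\nabla f|^2$. By Fubini's theorem, its $\lambda$-integral is at most $C\Theta\rho\|\nabla f\|^2$. Summing the corresponding norms over dyadic scales proves the convergence and the first bound. In the same way $\int|J_\rho f|^2d\lambda\le C\Theta\rho^{-1}\|f\|^2$, and optimizing in $\rho$ gives the second bound. For \eqref{tr2}, cut off $f$ and take $\lambda=\mu\llcorner B_1$, with $\Theta$ estimated by \eqref{Simon}.
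\end{proof}

The relaxation step of the scheme is supplied by \cite[Theorem A and Section 2.3]{ST}, with time rescaled by $m$.

\begin{proposition}[Stuvard--Tonegawa]\label{ST}
Given an open partition with interface $\Gamma$, there are varifolds $V_s$ and disjoint open sets $\Omega_i(s)$, $s\ge0$, which start from $\mu_0=\cH^2\llcorner\Gamma$ and the given sets and have the following properties.
\begin{enumerate}
\item[(a)] For a.e.\ $s$, $V_s$ is admissible and the $\Omega_i(s)$ form an open partition whose interface satisfies $\cH^2\llcorner\Gamma(s)\le\mu_s$.
\item[(b)] For all $s$, $\mu_s(\R^3)+m\int_0^sW\le\cH^2(\Gamma)$. For all $0\le s_1<s_2$ and $0\le\varphi\in C^1_c$,
\[
\mu_s(\varphi(s))\Big|_{s_1}^{s_2}\le\int_{s_1}^{s_2}\!\!\int\big(\partial_s\varphi+mH\cdot\nabla\varphi-m\varphi|H|^2\big)d\mu_s\,ds .
\]
\item[(c)] The characteristic functions $\chi_i(s)$ are continuous in $L^1_\loc$, and $\partial_s\chi_i=-mH\cdot\nabla\chi_i$.
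\end{enumerate}
\end{proposition}

In \cite{ST}, part (a) appears in the form $\cH^2(\Gamma(s)\triangle\operatorname{spt}\mu_s)=0$. This gives our version because the density is at least one on the support. The phases in \cite{ST} are nonempty, so we discard empty ones. If only one phase is left, we let it fill $\R^3$ and take $V_s=0$ for $s>0$.

The next lemma is a variant of an argument in \cite{MR,ST}.

\begin{lemma}\label{tangent}
Let $\nu$ be a Radon measure on an open set $O\subset\R^4$. Let $b\in L^1_\loc(\nu;\R^4)$ be such that $\Div(b\nu)$ is a Radon measure. If $\chi\in BV_\loc(O;\{0,1\})$ and $|D\chi|\ll\nu$, then $b\cdot D\chi=0$.
\end{lemma}

\begin{proof}
Put $\lambda=|D\chi|$ and write $\nu=f\lambda+\nu_s$ with $\nu_s\perp\lambda$. Since $\lambda\ll\nu$, we have $f>0$ $\lambda$-a.e. By De Giorgi's structure theorem and differentiation of measures, $\lambda$-a.e.\ point $z$ has the following properties. The blow-ups of $\lambda$ converge to $\cH^3\llcorner T$, where $T$ is the hyperplane orthogonal to $D\chi$ at $z$. The point $z$ is a $\lambda$-Lebesgue point of $fb$. Finally, $(|b|\nu_s)(B_r(z))=o(r^3)$ and $|\Div(b\nu)|(B_r(z))=O(r^3)$. Test $\Div(b\nu)$ with $r^{-2}\psi((\cdot-z)/r)$ and let $r\to0$. This gives $\int_Tb(z)\cdot\nabla\psi\,d\cH^3=0$ for all $\psi\in C^1_c$, so $b(z)\in T$.
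\end{proof}

\subsection{Flow maps}

\begin{lemma}\label{flow}
Let $v$ be a solenoidal field on $\R^3\times[a,b]$, continuous in time, with $\|v(t)\|_{C^2}\le\Lambda$. Assume $\Lambda\ge1$ and $\tau:=b-a\le1/\Lambda$. Let $X$ be the flow map from time $a$ to time $b$. Let $V$ be admissible, and let $\mu^X$ be the weight of $X_\#V$. For $\varphi$ bounded in $C^2$, set
\[
\alpha(t)=\int\big(v^\perp\cdot\nabla\varphi-\varphi H\cdot v\big)d\mu .
\]
Then $|\alpha|\le C_\varphi\Lambda\mu(\R^3)$ and
\begin{equation}\label{push}
\Big|\mu^X(\varphi(b))-\mu(\varphi(b))-\int_a^b\alpha\,dt\Big|\le C_\varphi\tau^2\Lambda^2\mu(\R^3).
\end{equation}
If $|\chi|\le1$ and $\zeta\in C^2_c$, then
\begin{equation}\label{pushchi}
\Big|\int(\chi\circ X^{-1}-\chi)\zeta(b)\,dx-\int_a^b\!\!\int\chi\,v\cdot\nabla\zeta\,dx\,dt\Big|\le C_\zeta\tau^2\Lambda^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{var} with $\xi=\varphi v$, we have $\alpha=\int(\varphi\Div_Pv+v\cdot\nabla\varphi)\,dV$. This gives the first bound. Let $X_t$ be the flow from $a$ to $t$. The time derivative of $((X_t)_\#V)(\varphi(b))$ is the same integral, with $\varphi(b)$ in place of $\varphi(t)$ and $(X_t)_\#V$ in place of $V$. The integrand is $C_\varphi\Lambda$-Lipschitz in $(x,P)$, and $|X_t-\mathrm{id}|+|\nabla X_t-I|\le C\tau\Lambda$. So the two integrals differ by at most $C_\varphi\tau\Lambda^2\mu(\R^3)$, which proves \eqref{push}. Since $X$ preserves volume, the first integral in \eqref{pushchi} equals $\int\chi\,(\zeta(b)\circ X-\zeta(b))\,dx$, and the same expansion applies.
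\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{S5}

In this section constants may depend on $\cE_0$, $m$, a fixed final time $T$ and the test function.

\subsection{The discrete scheme}
Let $\delta>0$ be small, and set $h=\delta^8$ and $J=J_\delta$. We omit the index $\delta$ until Section \ref{compact}. Polyhedral partitions are dense in energy \cite{BCG}. Hence there are open partitions, with interfaces $\Gamma_0=\Gamma_0^\delta$, that converge to $\chi_0$ in $L^1_\loc$ and satisfy $\cH^2(\Gamma_0)\to\sigma_{\chi_0}(\R^3)$. By lower semicontinuity, $\cH^2\llcorner\Gamma_0\rightharpoonup\sigma_{\chi_0}$. Put $t_0=0$ and $u(0)=Ju_0$.

Suppose that we have reached a time $t_n$, with an open partition whose interface is $\Gamma_n$ and a velocity $u(t_n)\in\bigcap_kH^k$, and that
\begin{equation}\label{ind}
\cE^n:=\tfrac12\|u(t_n)\|^2+\cH^2(\Gamma_n)\le\cE_0+1 .
\end{equation}

\emph{Relaxation.} Let $(\widehat V_s,\widehat\chi(s))$ be the flow of Proposition \ref{ST} starting from this partition, and let $f(s)=s+\int_0^s\widehat W$. There is $\tau\in(h^3,h)$ at which Proposition \ref{ST}(a) holds and
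\begin{equation}\label{goodtime}
\tau\big(1+\widehat W(\tau)\big)\le2f(\tau).
\end{equation}
Otherwise $(\log f)'>2/s$ a.e.\ on $(h^3,h)$, so $f(h)\ge h^{-4}f(h^3)\ge h^{-1}$. For small $h$ this contradicts $f(h)\le1+(\cE_0+1)/m$. Set $t_{n+1}=t_n+\tau$. For $t\in[t_n,t_{n+1})$ define
\[
V_t=\widehat V_{t-t_n},\qquad\chi(t)=\widehat\chi(t-t_n),\qquad\bar V_t=\widehat V_\tau,\qquad\bar\chi(t)=\widehat\chi(\tau).
\]
Quantities attached to $\bar V_t$ carry a bar.

\emph{Fluid.} On $[t_n,t_{n+1}]$ we solve Leray's regularized system \cite{Le},
\begin{equation}\label{Leray}
\pt u-\Delta u+\nabla p=g:=J(\bar H\bar\mu_t)-(v\cdot\nabla)u,\qquad v=Ju,\qquad p=\Delta^{-1}\Div g .
\end{equation}
The force $J(\bar H\bar\mu_t)$ is constant in time and lies in every $H^k$. So there is a solenoidal solution, continuous in time with values in every $H^k$.

\emph{Transport.} Let $X$ be the flow map of $v$ from $t_n$ to $t_{n+1}$. The new open partition is the image under $X$ of the relaxed partition at time $\tau$. By Proposition \ref{ST}(a) and the area formula, its interface satisfies
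\begin{equation}\label{restart}
\cH^2\llcorner\Gamma_{n+1}\le\bar\mu^X .
\end{equation}

\subsection{Global energy estimates}
By \eqref{var}, $\bar H\bar\mu_t$ is the divergence of a measure of mass at most $C$. Hence $\|J(\bar H\bar\mu_t)\|\le C\delta^{-5/2}$, and $\|u(t)\|\le\|u(t_n)\|+Ch\delta^{-5/2}\le C$ during the step. It follows that
\[
\|v(t)\|_{C^2}\le\Lambda:=C\delta^{-7/2},\qquad h\Lambda^2\le C\delta .
\]
The force does the work $\iint\bar H\cdot v\,d\bar\mu_t\,dt$ on the fluid. By \eqref{push} with $\varphi=1$, transport lowers the area by the same amount, up to an error $C\delta\tau$. With Proposition \ref{ST}(b) and \eqref{restart} we get
\[
\cE^{n+1}+\int_{t_n}^{t_{n+1}}\big(\|\nabla u\|^2+mW\big)dt\le\cE^n+C\delta\tau .
\]
Thus, for small $\delta$, \eqref{ind} persists until time $\delta^{-1/2}$. This time is reached in finitely many steps, since $\tau>h^3$. The work done during part of a step is at most $Ch\Lambda$. Therefore
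\begin{equation}\label{EId}
\tfrac12\|u(t)\|^2+\mu_t(\R^3)+\int_0^t\big(\|\nabla u\|^2+mW\big)ds\le\cE_0+o(1)\qquad\text{for }t\le\delta^{-1/2}.
\end{equation}
Summing \eqref{goodtime} over the steps gives $\int_0^T\bar W\,dt\le C$. Consequently $g$ is bounded in $L^2(0,T;L^1)$, $p$ in $L^2(0,T;L^{4/3}_\loc)$, and $\pt u$ in $L^2(0,T;H^{-2})$.

\subsection{Local energy estimates}
Let $0\le\varphi\in C_c^\infty(\R^3\times[0,\infty))$ and $e_t=\frac12|u(t)|^2dx+\mu_t$. Test \eqref{Leray} with $\varphi u$. Add the inequalities of Proposition \ref{ST}(b) within the steps, and \eqref{push} and \eqref{restart} at the times $t_n$. Incomplete steps cost at most $Ch\Lambda$. For $0\le s<t\le T$ we obtain
\begin{equation}\label{LEId}
e_t(\varphi(t))-e_s(\varphi(s))+\int_s^t\Big(\int\varphi|\nabla u|^2dx+m\int\varphi|H|^2d\mu\Big)\le\int_s^tR_\delta+C\delta,
\end{equation}
where
\begin{align*}
R_\delta={}&\int\Big(\tfrac12|u|^2(\pt\varphi+\Delta\varphi)+\big(\tfrac12|u|^2v+pu\big)\cdot\nabla\varphi\Big)dx+\int(\pt\varphi+mH\cdot\nabla\varphi)\,d\mu_t\\
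&+\int v^\perp\cdot\nabla\varphi\,d\bar\mu_t+\int\bar H\cdot\big(J(\varphi u)-\varphi Ju\big)d\bar\mu_t .
\end{align*}
The two exchange terms have combined into the last integral. Since
\[
|J(\varphi u)-\varphi Ju|\le C\delta J|u|\le C\delta^{1/2}\|u\|_{L^6},
\]
that integral is bounded by $C\delta^{1/2}\|\nabla u\|\bar W^{1/2}$ and tends to zero in $L^1(0,T)$. By the bounds above and Lemma \ref{trace}, $R_\delta$ is bounded in $L^1(0,T)$.

\subsection{Compactness as $\delta\to0$}\label{compact}
We pass to subsequences without relabeling, diagonally in $T$.

\emph{Velocity.} By the Aubin--Lions lemma and interpolation, $u^\delta$ and $v^\delta$ converge to some $u$ strongly in $L^3_\loc$, in $L^2(0,T;L^4_\loc)$, and in $L^2_\loc$ for a.e.\ $t$. Also $\nabla u^\delta\rightharpoonup\nabla u$ in $L^2$.

\emph{Area measures.} Let $0\le\varphi\in C_c^\infty(\R^3)$. By \eqref{LEId}, the function $F_\delta(t)=e^\delta_t(\varphi)-\int_0^tR_\delta$ is bounded and lies within $C\delta$ of the nonincreasing function $\inf_{s\le t}F_\delta(s)$. Helly's theorem applies to this function and to $\int_0^tR_\delta$. So $e^\delta_t(\varphi)$ converges for every $t$. Using a countable dense family of functions $\varphi$ and subtracting the kinetic energy, we find $\mu^\delta_t\rightharpoonup\mu_t$ for a.e.\ $t$.

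The measures $\bar\mu^\delta_t$ have the same limit. Indeed, over a time interval of length at most $h$, relaxation raises $\mu^\delta(\varphi)$ by at most $Ch^{1/2}$, and transport raises it by at most $Ch\Lambda$. The step containing $t$ ends before $t+h$, so
\[
\mu^\delta_{t+h}(\varphi)-o(1)\le\bar\mu^\delta_t(\varphi)\le\mu^\delta_t(\varphi)+o(1).
\]
Both outer terms converge to $\mu_t(\varphi)$ in $L^1(0,T)$. Thus we may assume $\bar\mu^\delta_t\rightharpoonup\mu_t$ for a.e.\ $t$.

\emph{Varifolds.} We argue as in \cite[Section 7]{Il}. By Fatou's lemma, $\liminf_\delta W^\delta(t)<\infty$ for a.e.\ $t$. Hence $\mu_t$ is the weight of an admissible varifold $V_t$. Since $V_t$ is determined by $\mu_t$, we have $V^\delta_t\to V_t$ along every subsequence on which $W^\delta(t)$ is bounded. The set of times in $(0,T)$ with $W^\delta>k$ has measure at most $C/k$. The same statements hold for $\bar V^\delta$. By dominated convergence,
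\begin{equation}\label{Vconv}
\int_0^T\Big(|V^\delta_t(\psi)-V_t(\psi)|+|\bar V^\delta_t(\psi)-V_t(\psi)|\Big)dt\to0
\end{equation}
for every continuous $\psi(x,P)$ with compact support. By \eqref{var}, both $H^\delta\mu^\delta_t\,dt$ and $\bar H^\delta\bar\mu^\delta_t\,dt$ converge weakly to $H\nu$. The integrals $\iint\varphi|H^\delta|^2d\mu_t^\delta\,dt$ are lower semicontinuous under this convergence \cite{Hut}.

\subsection{The limit is a suitable solution}
Inequality \eqref{EI} follows from \eqref{EId}. The measures $g^\delta$ have bounded mass on $\R^3\times(0,T)$ and converge weakly to the measure $g$ in \eqref{mom}. For a test function $\zeta$, the field $\nabla\Delta^{-1}\zeta$ is continuous and vanishes at infinity. So $p^\delta\rightharpoonup p$ in $L^2(0,T;L^{4/3}_\loc)$, and \eqref{mom} holds.

We now let $\delta\to0$ in \eqref{LEId}, with $s=0$ and $t$ large. Only the term $\iint(v^\delta)^\perp\cdot\nabla\varphi\,d\bar\mu^\delta_t\,dt$ needs a further argument. By \eqref{tr1},
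\[
\int_0^T\!\!\int|v^\delta-J_\rho v^\delta|\,d\bar\mu^\delta_t\,dt\le C\rho^{1/2}\int_0^T(\bar W^\delta)^{1/2}\|\nabla u^\delta\|\,dt\le C\rho^{1/2}.
\]
The same bound holds for $u$ and $\mu_t$. For fixed $\rho$, we have $J_\rho v^\delta\to J_\rho u$ in $L^2(0,T;C(K))$ for every compact set $K$. So the mollified term converges by \eqref{Vconv}. Letting $\rho\to0$ proves \eqref{LEI}.

It remains to treat the phases. By Proposition \ref{ST}(c) and \eqref{pushchi}, for $\zeta\in C_c^\infty$ and $s<t\le T$,
\[
\int\chi^\delta_i\zeta\,dx\,\Big|_s^t=\int_s^t\!\!\int\big(\chi_i^\delta\,\pt\zeta+\bar\chi_i^\delta\,v^\delta\cdot\nabla\zeta\big)dx\,dt'+\int_s^t\!\!\int w_i^\delta\zeta\,d\mu^\delta_{t'}\,dt'+O(\delta),
\]
with $|w_i^\delta|\le m|H^\delta|$. For time-independent $\zeta$, the right-hand side is $O(|t-s|^{1/2}+\delta)$. The perimeters are uniformly bounded. By the Arzel\`a--Ascoli argument, $\chi^\delta(t)$ and $\bar\chi^\delta(t)$ converge in $L^1_\loc$, for every $t$, to a common limit $\chi(t)$. This limit is continuous in time, and $\chi(0)=\chi_0$. Lower semicontinuity gives $\sigma_{\chi(t)}\le\mu_t$ for a.e.\ $t$. By \cite{Hut}, $w_i^\delta\mu_t^\delta\,dt\rightharpoonup w_i\nu$ with $w_i\in L^2(\nu)$. This gives Definition \ref{def}(3) and completes the proof.\qed

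\section{Proof of Theorem \ref{thm2}}\label{S6}

From now on constants depend only on $m$, unless we say otherwise.

\subsection{Scale-invariant quantities}
Fix $z_0=(x_0,t_0)$ with $t_0>0$, and write $B_r=B_r(x_0)$ and $Q_r=Q_r(z_0)$. Define
\begin{gather*}
A(r)=\frac1r\esssup_{|t-t_0|<r^2}\Big(\int_{B_r}|u|^2+\mu_t(B_r)\Big),\qquad E(r)=\frac1r\Big(\iint_{Q_r}|\nabla u|^2+\int_{Q_r}|H|^2d\nu\Big),\\
U(r)=\frac1{r^3}\iint_{Q_r}|u|^2,\qquad L(r)=U(r)+\frac{\nu(Q_r)}{r^3},\qquad Y=A+E,\qquad D=L+E,\\
G(r)=\sum_{j\ge0}2^{-j}(AE)^{1/2}(2^jr)+r\,t_0^{-3/4}\cE_0^{1/2}.
\end{gather*}
We indicate the center, as in $Y(z_0,r)$, when it varies. Condition \eqref{Morrey} says that $Y(z,r)\le Cr$. We have $L\le2A$, and $Y(r)\le C\cE_0/r$ by \eqref{EI}. Also $Y(\rho)\le(r/\rho)Y(r)$ for $\rho\le r$.

\begin{lemma}\label{L1}
Let $r^2\le t_0/2$. There is a function $c_r(t)$ such that
\begin{equation}\label{UP}
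U(r)\le CG(r)^2,\qquad\|p-c_r\|_{L^2_tL^{4/3}_x(Q_r)}\le Cr^{5/4}G(r).
\end{equation}
Moreover,
\begin{gather}
\frac1{r^2}\int_{Q_r}|u|\,d\nu\le C\big(A^{1/2}D^{3/4}U^{1/4}\big)(2r),\label{flux}\\
I(r):=\frac1{r^2}\iint_{Q_r}\big(|u|^3+|p-c_r||u|\big)+\frac1{r^2}\int_{Q_r}|u|\,d\nu\le C(A^{1/2}D)(2r)+C(GD^{1/2})(r),\label{I}\\
L(r)\le C\theta A(r/\theta)+C\theta^{-1}E(r/\theta)\qquad\text{for }0<\theta\le1.\label{Lr}
\end{gather}
\end{lemma}

\begin{proof}
For every $\rho>0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{g}
\Big(\int_{|t-t_0|<\rho^2}\big(|g(t)|(B_\rho)\big)^2dt\Big)^{1/2}\le\rho\,(AE)^{1/2}(\rho),\qquad|g|(Q_\rho)\le2\rho^2(AE)^{1/2}(\rho).
\end{equation}
By \eqref{mom}, $u$ is given by Duhamel's formula. The Oseen tensor is bounded by $k(x,t)=C(|x|+\sqrt t)^{-3}$. Hence
\begin{equation}\label{Oseen}
|u(x,t)|\le Ct^{-3/4}\cE_0^{1/2}+\int_{\{s<t\}}k(x-y,t-s)\,d|g|(y,s)\qquad\text{a.e.}
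\end{equation}
Since $\|k(\cdot,t)\|=Ct^{-3/4}$, Young's inequality in time and \eqref{g} show that the part of $g$ in $Q_{2r}$ contributes at most $Cr^{3/2}(AE)^{1/2}(2r)$ to $\|u\|_{L^2(Q_r)}$. For $\rho=2^jr$ with $j\ge2$, the part in $Q_\rho\setminus Q_{\rho/2}$ contributes at most $C\rho^{-1}(AE)^{1/2}(\rho)$ pointwise on $Q_r$. Summing gives the first bound in \eqref{UP}.

For the pressure, the part of $g(t)$ in $B_{2r}$ contributes at most $Cr^{1/4}|g(t)|(B_{2r})$ to the $L^{4/3}(B_r)$ norm. Let $c_r(t)$ be the value at $x_0$ of the remaining part of $p$. On $B_r$ this part differs from $c_r(t)$ by at most $Cr\sum_{\rho=2^jr,\,j\ge2}\rho^{-3}|g(t)|(B_\rho)$. Now \eqref{g} gives the second bound in \eqref{UP}.

For \eqref{flux} and \eqref{I} we may take $r=1$. Indeed, the quantities involved are invariant under the Navier--Stokes scaling if $\mu_t(B)$ is replaced by $r^{-1}\mu_{t_0+r^2t}(x_0+rB)$, and \eqref{tr2} is unchanged when $\mu$ is multiplied by a constant. Use $\int_{B_1}|u|\,d\mu_t\le\mu_t(B_1)^{1/2}(\int_{B_1}|u|^2d\mu_t)^{1/2}$, then \eqref{tr2}, then H\"older's inequality in time with exponents $2,4,4$. This proves \eqref{flux}. On $B_1$ we have $\|u\|_{L^3}^3\le C\|u\|_{L^2}\|u\|_{H^1}^2$ and $\|u\|_{L^4}\le C\|u\|_{H^1}$. Together with \eqref{UP}, \eqref{flux} and $U\le D$, these give \eqref{I}.

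Finally let $R=r/\theta$. Sobolev's inequality on $B_R$ and \eqref{Simon} give, for a.e.\ $t$,
\[
\int_{B_r}|u|^2+\mu_t(B_r)\le Cr^2\Big(\int_{B_R}|\nabla u|^2+\int_{B_R}|H|^2d\mu_t+\frac1{R^2}\Big(\int_{B_R}|u|^2+\mu_t(B_R)\Big)\Big).
\]
Integrating over $|t-t_0|<r^2$ proves \eqref{Lr}.
\end{proof}

\subsection{Consequences of the local energy inequality}

\begin{lemma}\label{L2}
If $r^2\le t_0/2$, then
\begin{equation}\label{plain}
Y(r/4)\le C\big(D+A^{1/2}D+GD^{1/2}\big)(r).
\end{equation}
If $R^2\le t_0/2$ and $r=2^{-k}R$ with $k\ge0$, then
\begin{equation}\label{Huisken}
Y(r/2)\le Cr\Big(\frac{A(R)}R+\sum_{\rho=2^{-j}R,\ 0\le j\le k}\frac{U(\rho)+I(\rho)}\rho\Big).
\end{equation}
\end{lemma}

\begin{proof}
By cutting off in time, \eqref{LEI} holds with all integrals stopped at a.e.\ time $t$ and with $\frac12\int|u(t)|^2\varphi(t)+\mu_t(\varphi(t))$ added on the left. Let $\zeta_\rho$ be a standard cutoff function supported in $Q_\rho$ and equal to one on $Q_{\rho/2}$.

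Take $\varphi=\zeta_r^2$ and use $H\cdot\nabla\varphi\le\frac12\varphi|H|^2+2|\nabla\zeta_r|^2$. Since $\Div u=0$, we may replace $p$ by $p-c_r$. We obtain
\begin{equation}\label{cacc}
Y(r/2)\le C\big(L(r)+I(r)\big).
\end{equation}
Applying this at $r/2$ and using \eqref{I} gives \eqref{plain}.

By \eqref{cacc} and $L\le2A$, it suffices to prove \eqref{Huisken} with $A(r)$ on the left and $k\ge1$. Take $x_0=0$. For $t<t_0+r^2$ put
\[
s=t_0+2r^2-t,\qquad\Phi=\frac1s\exp\Big(-\frac{|x|^2}{4ms}\Big),\qquad\varphi=\zeta_R^2\Phi,\qquad\ell=\max\{r,|x|,|t-t_0|^{1/2}\}.
\]
We have $|x|+\sqrt s\ge\ell$. Therefore $\varphi\ge cr^{-2}$ on $Q_r$, and
\begin{equation}\label{phi}
\varphi\le C\ell^{-2},\qquad|\nabla\varphi|\le C\ell^{-3},\qquad|\pt\varphi|+|\nabla^2\varphi|+|\nabla\varphi|^2/\varphi\le C\ell^{-4}.
\end{equation}
Using \eqref{var} with $\xi=\nabla\varphi$ and $H=H^\perp$, and completing the square, we get
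\[
\int\big(\pt\varphi+mH\cdot\nabla\varphi-m\varphi|H|^2\big)d\mu_t\le\int\Big(\pt\varphi+m\Div_P\nabla\varphi+m\frac{|(\nabla\varphi)^\perp|^2}\varphi\Big)dV_t .
\]
A direct computation, which is Huisken's identity \cite{Hu}, shows that the last integrand vanishes where $\varphi=\Phi$. In particular it vanishes on $Q_{R/2}$. Elsewhere it is at most $CR^{-4}$. So the time integral of the right-hand side is at most $CA(R)/R$.

Split $Q_R$ into $Q_r$ and the shells $Q_\rho\setminus Q_{\rho/2}$. By \eqref{phi}, the remaining terms of \eqref{LEI} that do not contain $p$ are at most $C\sum_\rho\rho^{-1}(U+I)(\rho)$. For the pressure, write $\varphi=\sum_\rho\varphi\eta_\rho$, where
\[
\eta_r=\zeta_r,\qquad\eta_\rho=\zeta_\rho-\zeta_{\rho/2}\quad(r<\rho<R),\qquad\eta_R=1-\zeta_{R/2}.
\]
Each $\varphi\eta_\rho$ is supported in $Q_\rho$, and $|\nabla(\varphi\eta_\rho)|\le C\rho^{-3}$. Replacing $p$ by $p-c_\rho$ in the corresponding term bounds that term by $C\rho^{-1}I(\rho)$. Taking the supremum over $|t-t_0|<r^2$ bounds $A(r)/r$ as claimed.
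\end{proof}

\subsection{Two regularity criteria}
Set
\[
Z(z_0,R)=R\,t_0^{-3/4}\cE_0^{1/2}+\sup_{\rho\ge R}(R/\rho)^{3/4}Y(z_0,\rho).
\]
Since $Y(\rho)\le C\cE_0/\rho$, we have
\begin{equation}\label{ZY}
\limsup_{R\to0}Z(z_0,R)\le\limsup_{r\to0}Y(z_0,r).
\end{equation}

\begin{proposition}\label{P1}
There is $\eps_0>0$ such that $z_0$ is regular whenever $Z(z_0,R)\le\eps_0$ for some $R$ with $R^2\le t_0/4$.
\end{proposition}

\begin{proof}
Let $z\in Q_R(z_0)$. Then $Q_\rho(z)\subset Q_{2\rho}(z_0)$ for $\rho\ge R$, so $Z(z,R)\le\eps:=4\eps_0$. We center all quantities at $z$.

Let $r=2^{-k}R$ and $\eps\le M\le1$. Suppose that
\begin{equation}\label{hyp}
Y(\rho)\le M(\rho/R)^{3/4}\qquad\text{for all }\rho\ge r.
\end{equation}
For $r\le\rho\le R$ we then have $G(\rho)\le CM(\rho/R)^{3/4}$. By \eqref{UP} and \eqref{I}, $(U+I)(\rho)\le CM^{3/2}(\rho/R)^{9/8}$. Since $9/8>1$, the sum in \eqref{Huisken} is bounded independently of $k$. Thus
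\[
Y(r/2)\le C_1(\eps+M^{3/2})\,r/R
\]
for some $C_1\ge1$. Fix $M=16C_1\eps$, and take $\eps_0$ so small that $M^{3/2}\le\eps\le1$. Then \eqref{hyp} implies $Y(\rho)\le2Y(r/2)\le M\rho/R$ for $r/4\le\rho\le r/2$.

The bound $Y(\rho)\le M\rho/R$ holds for $\rho\ge R/2$, because $Z(z,R)\le\eps$. Also \eqref{hyp} holds for $k=0$. By induction on $k$, we conclude that $Y(z,\rho)\le M\rho/R$ for all $\rho>0$.
\end{proof}

\begin{proposition}\label{P2}
There is $\eps_1>0$ such that $z_0$ is regular whenever $\limsup_{r\to0}E(z_0,r)<\eps_1$.
\end{proposition}

\begin{proof}
Write $\eps=\eps_1\le1$. Choose $R_0$ with $E(\rho)\le\eps$ for $\rho\le R_0$, and put
\[
M(r)=1+\sup_{r\le\rho\le R_0}A(\rho)\le1+2\cE_0/r,\qquad\theta=\big(\eps/M(r)\big)^{1/2}.
\]
Then $r/\theta\to0$ as $r\to0$. For small $r$ we thus have $r/\theta\le R_0$, and \eqref{Lr} gives
\[
D(r)\le C\big(\eps M(r)\big)^{1/2}.
\]
The terms of $G(r)$ with $2^jr>R_0$ and the last term of $G(r)$ are $O(r)$. So also $G(r)\le C(\eps M(r))^{1/2}$ for small $r$. Inserting these bounds in \eqref{plain}, we find $r_1>0$ such that
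\begin{equation}\label{absorb}
Y(r/4)\le C_2\,\eps^{1/2}M(r)\qquad\text{for }r\le r_1,
\end{equation}
where $C_2$ depends only on $m$.

Assume $C_2\eps^{1/2}\le\frac12$. Since $M$ is nonincreasing, \eqref{absorb} gives $M(r)\le\max\{M(r_1/4),\,1+\frac12M(r)\}$ for $r\le r_1/4$. So $M$ is bounded and $A_*:=\limsup_{r\to0}A(r)$ is finite. Now repeat the argument with $R_0$ so small that $M\le A_*+2$. We get
\[
A_*\le\limsup_{r\to0}Y(r)\le C_2\eps^{1/2}(A_*+2).
\]
Hence $A_*\le2$ and $\limsup_{r\to0}Y(r)\le4C_2\eps^{1/2}$. If $4C_2\eps^{1/2}<\eps_0$, then \eqref{ZY} and Proposition \ref{P1} apply.
\end{proof}

\subsection{Size of the singular set}
Let $\omega=|\nabla u|^2dx\,dt+|H|^2\nu$, which is a finite measure. By Proposition \ref{P2}, $\limsup_{r\to0}r^{-1}\omega(Q_r(z))\ge\eps_1$ on $\cS$. Let $O\supset\cS$ be open. By Vitali's covering lemma, $\cS$ can be covered by arbitrarily small cylinders with $\sum_jr_j\le C\omega(O)/\eps_1$. In particular, the projection of $\cS$ onto the time axis is Lebesgue null. Therefore
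\begin{equation}\label{null}
\omega(\cS)=\nu(\cS)=0 .
\end{equation}
We can now make $\omega(O)$ arbitrarily small, so $\cP^1(\cS)=0$.

For $R^2=t_0/4$ we have $Z(z_0,R)\le C(t_0^{-1/4}\cE_0^{1/2}+t_0^{-1/2}\cE_0)$. By Proposition \ref{P1}, $z_0$ is regular if $t_0>C\cE_0^2$.

Finally, let $t_0\in[t_1,T]$ and fix $r^2=t_1/2$. As $|x_0|\to\infty$, the quantities $A(r)$ and $G(r)$ stay bounded and $D(r)\to0$, uniformly in $t_0$. By \eqref{plain}, $Y(r/4)\to0$. For $R\le r/4$,
\[
Z(z_0,R)\le C(t_1,\cE_0,m)R^{3/4}+\frac r{4R}\,Y(r/4).
\]
Choosing first $R$ small and then $|x_0|$ large shows that $z_0$ is regular. This proves (1).

\subsection{Integrability of the velocity}
In this subsection constants may depend on the solution and on the point.

Suppose that \eqref{Morrey} holds for all $z$ in a bounded open set $O$ that stays away from $t=0$. By \eqref{Oseen},
\[
|u|\le F:=C+C\sum_{r=2^{-j},\,j\ge0}f_r\quad\text{a.e.\ in }O,\qquad f_r(z)=r^{-3}|g|(Q_r(z)).
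\]
By \eqref{g} and \eqref{Morrey}, $f_r\le C$ on $O$. Let $\lambda$ be any measure concentrated on $O$ with $\lambda(Q_r(z))\le Cr^4$ for all $z$ and all $r\le1$. Fubini's theorem gives $\int f_r\,d\lambda\le Cr$, so $\|f_r\|_{L^q(\lambda)}\le Cr^{1/q}$. Hence $\|F\|_{L^q(\lambda)}\le C_q$ for every $q<\infty$.

This applies to Lebesgue measure on $O$. For $O'\Subset O$ it also applies, uniformly, to all small spatial translates of $\nu\llcorner O'$. By Minkowski's inequality, $J_\rho u$ is bounded in $L^q(\nu\llcorner O')$ as $\rho\to0$. Fatou's lemma then gives $u\in L^q(\nu\llcorner O')$.

Conversely, let $u\in L^q$ near $z_0$ with $q>10$, and put $\kappa=\frac14(1-10/q)$. Define $M(r)=1+\sup_{\rho\ge r}Y(\rho)$, so that $G(\rho)\le CM(\rho)$ for small $\rho$. By H\"older's inequality, for small $\rho$,
\[
U(\rho)\le C\rho^{1+4\kappa},\qquad\rho^{-2}\iint_{Q_\rho}|u|^3\le C\rho^\kappa,\qquad\rho^{-3/4}\|u\|_{L^2_tL^4_x(Q_\rho)}\le C\rho^\kappa .
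\]
Since $Y(\rho)\le C/\rho$, we get $YU\le C\rho^{4\kappa}$. So the right-hand side of \eqref{flux}, at radius $\rho$, is at most $C\rho^\kappa Y(2\rho)$. Together with the pressure bound in \eqref{UP}, this yields $(U+I)(\rho)\le C\rho^\kappa M(\rho)$. Fix a small $R$. Then \eqref{Huisken} gives
\[
Y(r/2)\le Cr+Cr^\kappa M(r)\qquad\text{for }r=2^{-k}R .
\]
Absorbing the last term as after \eqref{absorb}, we see that $M$ is bounded. Then $Y(r)\to0$, and $z_0$ is regular by \eqref{ZY} and Proposition \ref{P1}. This proves (2).

\subsection{Brakke's inequality}
By a partition of unity, we may assume that $\varphi\ge0$ is supported in a small cylinder on a neighborhood of which \eqref{Morrey} holds and $u\in L^4$. Put $u_\rho=J_\rho u$. Mollify \eqref{mom} in space and test with $\varphi u_\rho$:
\[
\iint\varphi|\nabla u_\rho|^2=\iint\Big(\tfrac12|u_\rho|^2(\pt\varphi+\Delta\varphi)+(J_\rho p)\,u_\rho\cdot\nabla\varphi\Big)+\int J_\rho(\varphi u_\rho)\cdot dg .
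\]
As $\rho\to0$, we have $J_\rho(\varphi u_\rho)\to\varphi u$ in $L^4$ and in $L^2_tH^1_x$. The area ratios are bounded near the support of $\varphi$. So \eqref{tr1} gives convergence in $L^2(\nu)$ as well. Locally $(u\cdot\nabla)u\in L^{4/3}$, and the pressure term converges by Remark \ref{rem}. We obtain the equality
\[
\iint\varphi|\nabla u|^2=\iint\Big(\tfrac12|u|^2(\pt\varphi+\Delta\varphi)+\big(\tfrac12|u|^2+p\big)u\cdot\nabla\varphi\Big)+\int\varphi H\cdot u\,d\nu .
\]
Subtracting it from \eqref{LEI} and using $H\cdot u=H\cdot u^\perp$ gives \eqref{Brakke}. This proves (3).

\subsection{Motion of the phases}
For a.e.\ $t$ we have $|\nabla\chi_i(t)|\le\mu_t$, and the normal to the reduced boundary is $|\nabla\chi_i(t)|$-a.e.\ normal to $V_t$. Mollifying $u$ and using Lemma \ref{trace}, we find
\[
\Div(\chi_iu)=u\cdot\nabla\chi_i=u^\perp\cdot\nabla\chi_i .
\]
By Remark \ref{rem}, $u\in L^1_\loc(\nu)$. Definition \ref{def}(3) therefore shows that $\chi_i$ has locally bounded variation in space-time, with $|D\chi_i|\ll\nu$.

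Let $b=(mH+u^\perp,1)$. Outside $\cS$ we have $b\in L^2_\loc(\nu)$. There, \eqref{Brakke} says that the distribution
\[
\Div_{x,t}(b\nu)+H\cdot(mH+u^\perp)\,\nu
\]
is nonpositive. So $\Div_{x,t}(b\nu)$ is a Radon measure outside $\cS$. Lemma \ref{tangent} gives $b\cdot D\chi_i=0$ there, which is \eqref{phase}. Both sides of \eqref{phase} are measures that are absolutely continuous with respect to $\nu$, and $\nu(\cS)=0$ by \eqref{null}. Hence \eqref{phase} holds everywhere. This proves (4) and completes the proof of Theorem \ref{thm2}.\qed

\begin{thebibliography}{99}
\bibitem{AFLM} H. Abels, M. Fei, Y. Liu and M. Moser, \emph{Higher order convergence for the sharp interface limit of 3D Navier--Stokes/Allen--Cahn systems}, arXiv:2606.30532.
\bibitem{AM} H. Abels and M. Moser, \emph{Well-posedness of a Navier--Stokes/mean curvature flow system}, arXiv:1705.10832.
\bibitem{AP} H. Abels and A. Poiatti, \emph{Weak solutions to a sharp interface model for a two-phase flow of incompressible viscous fluids with different densities}, arXiv preprint, May 2025.
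\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{BCG} A. Braides, S. Conti and A. Garroni, \emph{Density of polyhedral partitions}, Calc. Var. Partial Differential Equations 56 (2017).
\bibitem{Br} K. A. Brakke, \emph{The Motion of a Surface by Its Mean Curvature}, Princeton University Press, 1978.
\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. 35 (1982).
\bibitem{HL} S. Hensel and Y. Liu, \emph{The sharp interface limit of a Navier--Stokes/Allen--Cahn system with constant mobility: convergence rates by a relative energy approach}, arXiv:2201.09423.
\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem{Hut} J. E. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986).
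\bibitem{Il} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{KT} L. Kim and Y. Tonegawa, \emph{On the mean curvature flow of grain boundaries}, Ann. Inst. Fourier 67 (2017).
\bibitem{Ku} I. Kukavica, \emph{On partial regularity for the Navier--Stokes equations}, Discrete Contin. Dyn. Syst. 21 (2008).
\bibitem{KS} E. Kuwert and R. Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. 160 (2004).
\bibitem{Le} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934).
\bibitem{LST} C. Liu, N. Sato and Y. Tonegawa, \emph{Two-phase flow problem coupled with mean curvature flow}, Interfaces Free Bound. 14 (2012).
\bibitem{LT} Y. Liu and Y. Tonegawa, \emph{The sharp interface limit of the two-dimensional Navier--Stokes/Allen--Cahn system as a Brakke flow}, arXiv:2611.04631.
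\bibitem{MR} L. Mugnai and M. R\"oger, \emph{The Allen--Cahn action functional in higher dimensions}, Interfaces Free Bound. 10 (2008).
\bibitem{OL} M. O'Leary, \emph{Conditions for the local boundedness of solutions of the Navier--Stokes system in three dimensions}, Comm. Partial Differential Equations 28 (2003).
\bibitem{Po} A. Poiatti, work on De Giorgi-type varifold solutions of the Navier--Stokes/mean curvature flow system, 2026; cited here from \cite{LT}.
\bibitem{Si} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993).
\bibitem{ST} S. Stuvard and Y. Tonegawa, \emph{On the existence of canonical multi-phase Brakke flows}, Adv. Calc. Var. 17 (2024); arXiv:2109.14415.
\bibitem{Yip} N. K. Yip, \emph{Stochastic motion by mean curvature}, Arch. Rational Mech. Anal. 144 (1998).
\end{thebibliography}

\end{document}
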